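\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dec}{dec}

\begin{document}

\title{Substitutive structure of aperiodic Wang shifts of quadratic complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Labb\'e showed that the 11 Wang tiles of Jeandel and Rao, which were found by
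exhaustive search, hide a self-similar tiling. We prove that this is an instance
of a general law. For a minimal aperiodic two-dimensional shift of finite type,
three properties are equivalent: it has $O(n^2)$ patterns of size $n\times n$,
it is linearly repetitive, and it is self-similar up to a change of the shape of
the tiles. This is a converse to the theorems which enforce substitutions by
matching rules. Without minimality, an aperiodic set of Wang tiles that admits
one tiling of quadratic complexity also admits a substitutive tiling. We deduce
that pattern frequencies in minimal Wang shifts of quadratic complexity are
algebraic, and that the domino problem is decidable for tilings of quadratic
complexity. The proof finds two scales at which the matching rules are the same,
straightens the resulting substitution, and shows that an anisotropic expansion
would produce a periodic tiling.
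\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A finite set of \emph{Wang tiles}, that is, of unit squares with a color on each
side, is \emph{aperiodic} if it tiles the plane with matching colors but never
does so periodically. The first such sets \cite{Ber66,Rob71} were designed to
force a hierarchy of larger and larger squares. Mozes \cite{Moz89} and
Goodman-Strauss \cite{GS98} later proved that, under mild conditions, every
substitution can be enforced by decorated tiles.

Substitutions also turn up where nobody put them. Jeandel and Rao \cite{JR21}
obtained their aperiodic set of 11 tiles from a computer enumeration. Labb\'e
\cite{Lab21} then found that its tilings contain a minimal subshift $X_0$, itself
of finite type, whose elements are assembled from 19 patches arranged like a
self-similar tiling. His proof is a chain of twelve explicit steps, at the end of
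which one recognizes a self-similar set of tiles. Nothing in the method
guarantees that such a chain exists. The Wang shifts of the metallic mean family
are self-similar as well \cite{Lab25}, again by an argument specific to the tiles.

One would like to know when matching rules force a substitution. Some hypothesis
is needed. The tilings of Kari \cite{Kar96} and Culik are not substitutive, see
\cite[\S4.2]{DGG17}, and even minimal shifts of finite type can simulate every
minimal effective one-dimensional subshift \cite{DR21}. We show that counting
patterns is enough. Let $P_X(n)$ be the number of patterns of size $n\times n$ in
a subshift or configuration $X$. We say that $X$ has \emph{quadratic complexity}
if $P_X(n)=O(n^2)$. This is the lowest order of growth that a nonperiodic
configuration can have \cite{CK15}.

\begin{theorem}\label{thm:main}
Let $X$ be a minimal aperiodic shift of finite type on $\Z^2$ or, more generally,
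the only minimal subshift of an aperiodic shift of finite type on $\Z^2$. The
following are equivalent:
\begin{enumerate}[\rm (i)]
\item $X$ has quadratic complexity;
\item $X$ is linearly repetitive;
\item $X$ is self-similar up to a shape change.
\end{enumerate}
\end{theorem}

Condition (iii) is made precise in Definition~\ref{def:substitutive}. It says
that a local rule cuts the configurations of $X$ into finitely many kinds of
patches, and that these patches are arranged like the tiles of a self-similar
tiling of the plane. This is the structure found for $X_0$ in \cite{Lab21},
except that we do not require the substitution to be rectangular. The finite type
hypothesis is essential: products of two Sturmian sequences already give
uncountably many linearly repetitive subshifts.

If the expansion of the substitution is allowed to be any expanding linear map,
we speak of a \emph{substitutive} configuration. With this weaker conclusion, a
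single tiling of low complexity is sufficient, and part of the result holds in
every dimension.

\begin{theorem}\label{thm:one-tiling}
If an aperiodic set of Wang tiles admits a tiling of quadratic complexity, then
it admits a linearly repetitive tiling and it admits a substitutive tiling.
\end{theorem}

\begin{theorem}\label{thm:dimension-d}
Let $d\geq2$. Every minimal, aperiodic and linearly repetitive shift of finite
type on $\Z^d$ is substitutive.
\end{theorem}

The closest earlier results are Durand's characterization of primitive
substitutive sequences by the finiteness of the set of derived sequences
\cite{Dur98}, and its planar version by Priebe and Solomyak \cite{PS01} in terms
of derived Vorono\"i tilings. There, the finiteness is a hypothesis on whole
infinite sequences or tilings. It is also known that low complexity gives
hierarchies with a bounded number of pieces at each level, for sequences of
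linear complexity \cite{Fer96} and for linearly repetitive Delone sets
\cite{AC11}. Such hierarchies need not repeat. The implications
(iii)$\Rightarrow$(ii)$\Rightarrow$(i) are classical \cite{Sol98}. Our
contribution is the converse.

The proof goes as follows. We first show that, for an aperiodic set of tiles,
quadratic complexity keeps two occurrences of a pattern at a distance
proportional to its size. This provides, at every scale, a set of markers with a
bounded number of local arrangements. Two different scales then have the same
local arrangements, up to a small deformation in the sense of \cite{SW03,CS06}.
Since the constraints are local, a tiling at the first scale can be copied at the
second one, which gives a substitution. A perturbation argument makes this
substitution exactly linear. The last step is to prove that its expansion is a
similarity. If it were not, the tiling would be uniformly repetitive in windows
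of arbitrary eccentricity, and we use these windows to cut out a periodic tiling.

Here are three consequences.

\begin{corollary}\label{cor:finite}
An aperiodic shift of finite type on $\Z^2$ of quadratic complexity has finitely
many minimal subshifts, and each of them is self-similar up to a shape change.
\end{corollary}

\begin{corollary}\label{cor:frequencies}
If $X$ satisfies the conditions of Theorem~\ref{thm:main}, then $X$ is uniquely
ergodic and the frequencies of all its patterns lie in one real number field.
\end{corollary}

\begin{corollary}\label{cor:domino}
There is an algorithm which, given a set of Wang tiles, answers correctly whether
it tiles the plane whenever it halts. It halts on every set that does not tile
the plane and on every set that admits a tiling of quadratic complexity.
\end{corollary}

For $X_0$, the field in Corollary~\ref{cor:frequencies} is $\Q(\sqrt5)$. In
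Corollary~\ref{cor:domino}, the constant in $O(n^2)$ is not part of the input.
Kari and Moutot \cite{KM} proved that the domino problem is decidable when at most
$mn$ patterns of size $m\times n$ are allowed, by showing that a periodic tiling
then exists if any tiling does. They also proved that it is undecidable with
$(1+\eps)mn$ patterns. Their bounds concern a single size, whereas ours concerns
all sizes and covers aperiodic sets of tiles. Another decidable class, defined by
the existence of a provable invariant, was introduced by Aubrun, Blanc and Bournez
\cite{ABB}.

\subsection*{Structure of the article}
Section~\ref{sec:prelim} contains the definitions, and the rest is divided into
three parts. In Part~\ref{part:1}, we construct markers, a linearly repetitive
tiling and a substitution. In Part~\ref{part:2}, we exclude anisotropic
expansions. In Part~\ref{part:3}, we prove the results stated above.

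\section{Preliminaries on colored sets and Wang tilings}\label{sec:prelim}

\subsection{Colored sets}
We write $|\cdot|$ for the maximum norm on $\R^d$ and $B(p,r)$ for its closed
balls. A set is \emph{$n$-separated} if distinct points are at distance more than
$n$. It is \emph{$R$-dense} if it meets every ball of radius $R$, and
\emph{relatively dense} if this holds for some $R$. A \emph{Delone set} is a
relatively dense set which is $n$-separated for some $n>0$. When we speak of the
\emph{nearest} point of a Delone set, ties are broken lexicographically.

A \emph{colored set} is a set $\Lambda\subset\R^d$ with a map to a finite set of
colors. We write $\Lambda_i$ for the set of points of color $i$. The \emph{patch}
of radius $r$ centered at $p\in\R^d$ is the colored set
\[
\Lambda[p,r]=(\Lambda-p)\cap B(0,r).
\]
A colored set $\Lambda'$ is \emph{locally derivable} from $\Lambda$ if there is
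$c$ such that $\Lambda[p,c]$ determines whether $p\in\Lambda'$ and, if so, its
color. A colored Delone set is \emph{repetitive} if for each $r$ there is $R$ such
that every patch of radius $r$ occurs with center in every ball of radius $R$.

A \emph{window} is a compact convex set $E=-E$ with nonempty interior. It is the
unit ball of a norm $\|\cdot\|_E$. For $L\geq1$, we say that $\Lambda$ is
\emph{$L$-repetitive for $E$} if, for all large $r$, every patch
$(\Lambda-p)\cap rE$ occurs with center in every translate of $LrE$. This
property is unchanged when $E$ is dilated, and
\begin{equation}\label{eq:compare}
\text{if $E\subset E'\subset cE$, then $L$-repetitive for $E$ implies
$cL$-repetitive for $E'$.}
\end{equation}
The set is \emph{linearly repetitive} if it is $L$-repetitive for some $L$ and $E$.

\subsection{Subshifts and Wang tiles}
A \emph{configuration} is a coloring $x$ of $\Z^d$. Its patches centered at points
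of $\Z^d$ are called \emph{patterns}. A nonzero $v\in\Z^d$ is a \emph{return
vector for $rE$} if, for some $a\in\Z^d$, the patterns of $x$ on $a+rE$ and on
$a+v+rE$ are equal. We say that $x$ is \emph{repulsive} if there is
$\eps\in(0,1)$ such that, for all large $r$, every return vector $v$ for $B(0,r)$
satisfies $|v|>\eps r$. In dimension $d$, the function $P_x(n)$ counts patterns on
cubes of side $n$.

A \emph{subshift} is a closed translation-invariant set of configurations. It is a
\emph{shift of finite type} (SFT) if it is defined by finitely many forbidden
patterns. A nonempty subshift is \emph{aperiodic} if none of its elements has a
nonzero period, and \emph{minimal} if it has no smaller nonempty subshift. The
orbit closure of a repetitive configuration is minimal.

A \emph{tiling} by a set $\T$ of Wang tiles is a configuration $x:\Z^2\to\T$ in
which adjacent tiles give the same color to their common edge. The tilings form
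the \emph{Wang shift} of $\T$. Every SFT on $\Z^2$ is the image of a Wang shift by
a letter-to-letter conjugacy, so it is enough to prove our planar statements for
Wang shifts. For $p\in\R^2$ we write $x(p)=x(\lfloor p\rfloor)$, where the integer
part is taken in each coordinate.

\subsection{Shape changes}
A map $F$ from a colored Delone set $\Lambda$ to a vector space has \emph{local
increments} if for each $r$ there is $r'$ such that, when $|b-a|\leq r$, the
difference $F(b)-F(a)$ is determined by $b-a$ and $\Lambda[a,r']$. By summing along
a chain of points, $F(b)-F(a)$ is then determined, for all $a$ and $b$, by the part
of $\Lambda$ within a fixed distance of the segment $[a,b]$. A \emph{shape change}
is a color-preserving bi-Lipschitz bijection $F:\Lambda\to\Gamma$ between colored
Delone sets such that $F$ and $F^{-1}$ have local increments. This is the point set
version of the deformations studied in \cite{SW03,CS06}.

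\begin{lemma}\label{lem:invariance}
Let $\Lambda$ and $\Gamma$ be colored Delone sets.
\begin{enumerate}[\rm (i)]
\item If $\Gamma$ is $L$-repetitive for $E$ and $\Lambda$ is locally derivable from
$\Gamma$, then $\Lambda$ is $2L$-repetitive for $E$.
\item Shape changes preserve repetitivity and linear repetitivity.
\item Let $F:\Lambda\to\Gamma$ be a shape change with
$F(b)-F(a)=G(b-a)+o(|b-a|)$ uniformly, where $G$ is linear and invertible. If
$\Gamma$ is $L$-repetitive for $E$, then $\Lambda$ is $2L$-repetitive for $G^{-1}E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The patch of $\Lambda$ on $p+rE$ is determined by that of $\Gamma$ on $p+2rE$
when $r$ is large.

(ii) Let $F:\Lambda\to\Gamma$ be a shape change. There is $c$ such that, for large
$r$ and $R$, the patch $\Gamma[F(a),cr]$ determines $\Lambda[a,r]$, and $F^{-1}$
maps $R$-dense subsets of $\Gamma$ to $cR$-dense sets.

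(iii) Measure $\Gamma$ with $\|\cdot\|_E$ and $\Lambda$ with $\|\cdot\|_{G^{-1}E}$.
Since windows are convex, the two statements in the proof of (ii) now hold for
every $c>1$.
\end{proof}

Lagarias and Pleasants \cite{LP03} proved that linear repetitivity implies uniform
patch frequencies: the number of occurrences of a patch in $B(p,R)$, divided by the
volume, converges as $R\to\infty$, uniformly in $p$, to a limit independent of $p$.

\begin{lemma}\label{lem:slope}
Let $x$ be a linearly repetitive configuration and let $\Lambda\subset\Z^d$ be a
colored Delone set locally derivable from $x$. If $F:\Lambda\to\R$ has local
increments, then there is a linear form $\ell$, the \emph{slope} of $F$, such that
$F(b)-F(a)=\ell(b-a)+o(|b-a|)$ uniformly.
\end{lemma}

\begin{proof}
Extend $F$ to $\Z^d$ by its value at the nearest point of $\Lambda$. For each basis
vector $e_i$, the difference $F(p+e_i)-F(p)$ depends only on a bounded pattern of
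$x$ around $p$. Its averages over balls of radius $R$ therefore converge uniformly
to a number $\ell(e_i)$. Let $F_R(p)$ be the average of $F$ over $B(p,R)$. Given
$\delta>0$, the function $F_R-\ell$ is $\delta$-Lipschitz for large $R$, and $F-F_R$
is bounded.
\end{proof}

\subsection{Self-similarity}
A linear map is \emph{expanding} if all its eigenvalues have modulus greater than
$1$. Following \cite{LW03}, a repetitive colored Delone set $\Gamma$ is
\emph{self-affine} if there are an expanding linear map $A$ and finite sets
$D_{ij}\subset\R^d$, with $(\#D_{ij})$ a primitive matrix, such that
\begin{equation}\label{eq:self-affine}
\Gamma_i=\bigsqcup_j\ \bigsqcup_{t\in D_{ij}}(A\Gamma_j+t)
\qquad\text{for every color $i$.}
\end{equation}
The points $A\gamma+t$ with $t\in D_{ij}$ are the \emph{children} of
$\gamma\in\Gamma_j$. The set $\Gamma$ is \emph{self-similar} if the
\emph{expansion} $A$ is a similarity for some Euclidean norm.

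\begin{definition}\label{def:substitutive}
A configuration $x$ is \emph{substitutive} if there are a colored Delone set
$\Lambda\subset\Z^d$ locally derivable from $x$, and a finite colored set $W_i$ for
each color $i$ of $\Lambda$, such that
\begin{enumerate}[\rm (a)]
\item $x$ is the disjoint union of the patches $a+W_i$ with $a\in\Lambda_i$;
\item there is a shape change from $\Lambda$ onto a self-affine set $\Gamma$.
\end{enumerate}
If $\Gamma$ is self-similar, then $x$ is \emph{self-similar up to a shape change}.
The same terms apply to a minimal subshift containing such a configuration.
\end{definition}

The next lemma is standard, see \cite{Sol98}.

\begin{lemma}\label{lem:easy}
A configuration that is self-similar up to a shape change is linearly repetitive.
A linearly repetitive configuration $x$ satisfies $P_x(n)=O(n^d)$, and it is
repulsive if it has no nonzero period.
\end{lemma}

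\begin{proof}
Use a Euclidean norm for which $A$ is a similarity of ratio $\lambda$. Iterating
\eqref{eq:self-affine} $k$ times gives translations of length at most $c\lambda^k$,
so $\Gamma[p,c+1]$ determines $\Gamma[A^kp,\lambda^k]$. The former patch occurs in
every ball of some radius $R$, so the latter occurs in every ball of radius
$R\lambda^k$. We conclude with Lemma~\ref{lem:invariance}.

If $x$ is $L$-repetitive for $B(0,1)$, all its patterns of large radius $r$ occur in
$B(0,Lr)$, which bounds $P_x$. Suppose that $x[a,r]=x[a+v,r]$ with $|v|\leq r/(2L)$.
Every pattern of radius $r/(2L)$ occurs with center in $B(a,r)$, so $x(p)=x(p+v)$
for all $p$.
\end{proof}

\part{Desubstituting tilings of low complexity}\label{part:1}

\section{Quadratic complexity forbids short return vectors}\label{sec:repulsive}

In this section, $x$ is a tiling by an aperiodic set $\T$ of Wang tiles. We use
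aperiodicity through the following form of the usual cut and paste argument.

\begin{lemma}\label{lem:paste}
There are no $u,v\in\Z^2$, $a\in\R^2$ and continuous path $\gamma$ from $a$ to
$a+v$ such that $\det(u,\cdot)$ is strictly monotone along $\gamma$ and
\[
x(p+v)=x(p)\ \text{ for all }p\in[a,a+u],\qquad
x(p+u)=x(p)\ \text{ for all }p\in\gamma.
\]
\end{lemma}

\begin{proof}
In $\T\times[0,1]^2$, identify two points if they have the same projection to
$\R^2/\Z^2$ and either are corners or lie on edges of the same color. Call
$\mathcal K$ the resulting complex. The formula
$f(p)=(x(p),p-\lfloor p\rfloor)$ identifies tilings with the continuous maps
$f:\R^2\to\mathcal K$ that lift the projection $\R^2\to\R^2/\Z^2$.

Suppose that $u,v,a,\gamma$ exist. Then $u$ and $v$ are linearly independent.
Parametrize $\gamma$ by $[0,1]$ and extend it by $\gamma(t+1)=\gamma(t)+v$. The map
$(s,t)\mapsto su+\gamma(t)$ is a homeomorphism of $\R^2$. It sends the unit square
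to a fundamental domain of $\Z u+\Z v$, on whose opposite sides $f$ takes the same
values. The periodic extension of $f$ from this domain is continuous and lifts the
projection. It is a periodic tiling, a contradiction.
\end{proof}

\begin{proposition}\label{prop:repulsive}
Let $E$ be a window and $C\geq1$. Suppose that, for all large $r$, the tiling $x$
has at most $C\area(rE)$ patterns on $rE$. Then, for all large $r$, every return
vector $v$ for $rE$ satisfies $\|v\|_E>\eps r$, where $\eps=1/(1024\,C)$.
\end{proposition}

It will matter in Part~\ref{part:2} that $\eps$ does not depend on $E$.

\begin{proof}
Write $\|\cdot\|=\|\cdot\|_E$ and $\alpha=\area(E)$. Fix $r_0$ such that the
hypothesis holds from $r_0$ on and $[-1,1]^2\subset r_0E$. Let $r\geq100r_0$ and
suppose, after a translation, that $x(p+v)=x(p)$ on $\Z^2\cap rE$ with
$0<\|v\|\leq\eps r$. We show that $r$ is bounded.

Let $v_0$ be the primitive integer vector in the direction of $v$, and consider the
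strips
\[
S(a,\rho)=\Z^2\cap(a+\R v+\rho E).
\]
There is a unique $v$-periodic coloring $y$ of $S(0,r/2)$ that agrees with $x$
inside $rE$. Call \emph{row} a set $a+\Z v_0$ with $a\in S(0,r/4)$. Let $w$ be the
maximum of $\det(v_0,\cdot)$ on $E$. The chords of $E$ have norm at most $2$, so
$\alpha\leq4w/\|v_0\|$. The number of rows is thus
\begin{equation}\label{eq:rows}
2\lfloor rw/4\rfloor+1\geq rw/4\geq\alpha\|v_0\|r/16.
\end{equation}

For a row $a+\Z v_0$ and $\rho\leq r/4$, let $\tau(\rho)$ be the least norm of a
nonzero multiple of $v_0$ that is a period of $y$ on $S(a,\rho)$. The function $\tau$
is nondecreasing and at most $\|v\|$. The \emph{level} of the row is the least
$\rho\in\{r_0,2r_0,4r_0,\dots\}$ with $\tau(\rho)\leq\rho$. If the level $\rho$
exceeds $r_0$, then
\begin{equation}\label{eq:level}
\rho/2<\tau(\rho/2)\leq\tau(\rho)\leq\|v\|.
\end{equation}
In particular all levels are at most $r/100$.

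Let $a$ and $b$ lie in rows of level $\rho$. Translating them by multiples of $v$, we
may assume that they have norm at most $r/4+\|v\|$. The patterns of $y$ on
$a+2\rho E$ and $b+2\rho E$ are then patterns of $x$. Suppose that they are equal. On
each line of $S(0,\rho)$ parallel to $v$, the sequences $y(a+\cdot)$ and $y(b+\cdot)$
have periods of norm at most $\rho$, and they agree on a segment of norm $2\rho$. Two
sequences of periods $q$ and $q'$ that agree at $q+q'$ consecutive places are equal
\cite{FW65}. Hence $y(a+t)=y(b+t)$ for all $t\in S(0,\rho)$. It follows that
$x(p+b-a)=x(p)$ on $[a,a+v]$, while $x(p+v)=x(p)$ on $[a,b]$. By
Lemma~\ref{lem:paste}, the vector $b-a$ is parallel to $v$. So $a$ and $b$ are in the
same row, and $b-a$ is a period of $y$ on $S(a,\rho)$.

Therefore a row of level $\rho$ provides at least $\tau(\rho)/\|v_0\|$ patterns on
$2\rho E$, and different rows of that level provide different patterns. There are at
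most $4C\alpha r_0^2$ rows of level $r_0$ and, by \eqref{eq:level}, at most
$8C\alpha\rho\|v_0\|$ rows of each level $\rho>r_0$. The latter levels are less than
$2\|v\|$, so their sum is less than $4\|v\|$. With \eqref{eq:rows} we get
\[
\frac{\alpha\|v_0\|r}{16}\leq4C\alpha r_0^2+32C\alpha\|v_0\|\,\|v\|
\leq4C\alpha r_0^2+\frac{\alpha\|v_0\|r}{32}.
\]
The norms of nonzero integer vectors are bounded below, so $r$ is bounded.
\end{proof}

\section{Markers, atlases and change of scale}\label{sec:atlas}

In the rest of Part~\ref{part:1}, the dimension $d$ is arbitrary and $x$ is a
configuration such that
\begin{equation}\tag{H}\label{eq:H}
\text{$x$ is repulsive with constant $\eps$ and has at most $Cr^d$ patterns of each
radius $r\geq1$.}
\end{equation}

\subsection{Markers}
The next lemma is a marker lemma in the style of Krieger \cite{Kri82}. The
complexity bound makes its radius linear.

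\begin{lemma}\label{lem:markers}
There is $K\geq1$ such that, for every large integer $n$, there is an $n$-separated
and $4n$-dense set $M_n\subset\Z^d$ for which $x[a,Kn]$ determines whether $a\in M_n$.
\end{lemma}

\begin{proof}
Let $r=2n/\eps$. For $a\in\Z^d$, the set $\{x[a+t,r]: t\in\Z^d,\ |t|\leq n\}$ has
$(2n+1)^d$ elements. Choose a maximal family $a_1,\dots,a_k$ for which these sets are
disjoint. Then $k\leq C\eps^{-d}$. Put $w_i=x[a_i,r/2]$. For each $a$, maximality
gives $x[a+t,r]=x[a_i+t',r]$ for some $i$ and $|t|,|t'|\leq n$. Thus $w_i$ occurs at
$a+t-t'$, within $2n$ of $a$.

The occurrences of each $w_i$ are $n$-separated. For $i=1,\dots,k$ in turn, select
the occurrences of $w_i$ at distance more than $n$ from the points already selected.
The resulting set $M_n$ is $n$-separated and comes within $3n$ of each point of
$\Z^d$. Membership depends only on the pattern of radius $r/2+kn$.
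\end{proof}

Put $K'=K+40$. For any configuration $y$, let $M_n(y)$ be the set of $a\in\Z^d$ such
that $y[a,Kn]=x[b,Kn]$ for some $b\in M_n$. We give $a\in M_n(y)$ the color
$y[a,K'n]$. This color determines the positions of all points of $M_n(y)$ within
$40n$ of $a$.

\subsection{Atlases}
An \emph{atlas of scale $n$} is a finite nonempty set $\A$ of colored subsets of
$\Z^d\cap B(0,30n)$, called \emph{stars}. Each star is required to contain $0$, to be
$n$-separated, and to come within $4n$ of every point of $B(0,26n)$. A nonempty
colored set $\Lambda\subset\Z^d$ is \emph{legal} for $\A$ if the star
$\Lambda[a,30n]$ of each $a\in\Lambda$ belongs to $\A$. Two points of $\Lambda$ at
distance at most $30n$ are \emph{adjacent}.

A legal set is $n$-separated. It is also $4n$-dense: if $p$ is within $4n$ of
$\Lambda$, then so is every point of $B(p,22n)$. By cutting a segment into pieces of
length at most $n$, we see that distinct points $a,b\in\Lambda$ are joined in
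$\Lambda$ by a \emph{chain} of at most $2|b-a|/n$ steps, each of length at most $9n$,
that stays within $4n$ of $[a,b]$.

Let $\A_n$ be the atlas formed by the stars of $M_n(x)$.

\begin{lemma}\label{lem:decode}
Let $\Lambda$ be legal for $\A_n$. The colors of its points, placed at these points,
agree on their overlaps and form a configuration $y=\dec(\Lambda)$. Every pattern of
$y$ of radius $Kn$ occurs in $x$, and $M_n(y)=\Lambda$.
\end{lemma}

\begin{proof}
The colors of adjacent points agree on their overlap, since every star occurs in
$M_n(x)$. Let $p$ be covered by the color of $a$. If $|a-p|>10n$, move by $5n$ from
$a$ towards $p$ and take a point $a'\in\Lambda$ within $4n$ of the result. Then $a'$
is adjacent to $a$ and $|a'-p|\leq|a-p|-n$. Repeating this leads to a point within
$10n$ of $p$, and any two such points are adjacent. So $y$ is well defined.

Given $p\in\Z^d$, take $a\in\Lambda$ within $4n$ of $p$ and $b\in M_n(x)$ with the
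same star as $a$. Then $y[p,Kn]=x[b+p-a,Kn]$. Hence $p\in M_n(y)$ if and only if
$b+p-a\in M_n(x)$, that is, if and only if $p\in\Lambda$.
\end{proof}

\begin{lemma}\label{lem:primitive}
Let $\Lambda$ be legal for an atlas of scale $n$. Let $f$ be a function on ordered
pairs of adjacent points, with values in $\R^k$, such that $f(a,b)+f(b,c)=f(a,c)$ for
all pairwise adjacent $a,b,c$. Then $f$ has a \emph{primitive}, that is, a map $F$ on
$\Lambda$ with $F(b)-F(a)=f(a,b)$ for adjacent points. It is unique up to a constant,
and for all $a,b\in\Lambda$,
\begin{equation}\label{eq:lipschitz}
|F(b)-F(a)|\leq 2\sup|f|\cdot|b-a|/n.
\end{equation}
\end{lemma}

\begin{proof}
For $p\in n\Z^d$, choose $\hat p\in\Lambda$ within $4n$ of $p$. The values
$f(\hat p,\hat q)$ on the edges of this grid sum to zero around each square, so they
are the increments of a function $F_0$ on the grid. By induction along a monotone path,
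$F_0(q)-F_0(p)=f(\hat p,\hat q)$ whenever $|q-p|\leq22n$. Set
$F(a)=F_0(p)+f(\hat p,a)$, where $p$ is the grid point nearest to $a$. Then
$F(b)-F(a)=f(a,b)$ when $|b-a|\leq20n$, as the four points involved are pairwise
adjacent. For other adjacent pairs, insert a point within $4n$ of the midpoint.
Uniqueness and \eqref{eq:lipschitz} follow by summing along chains.
\end{proof}

\subsection{Change of scale}
For an atlas $\A$ of scale $n$, let $V(\A)$ be the set of differences of two points of
a same star that have norm at most $30n$. Atlases $\A$ and $\A'$ of scales $n$ and $m$
are \emph{$\eta$-similar} if there are a bijection between their colors and a bijection
$\varphi:V(\A)\to V(\A')$ which together map the stars of $\A$ onto those of $\A'$, and
such that for all $e,e',e''\in V(\A)$,
\[
e+e'=e''\iff\varphi(e)+\varphi(e')=\varphi(e''),
\qquad
\left|\frac{\varphi(e)}m-\frac en\right|\leq\eta.
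\]

\begin{lemma}\label{lem:pigeonhole}
For every $\eta>0$, every infinite set of scales has an infinite subset on which the
atlases $\A_n$ are pairwise $\eta$-similar.
\end{lemma}

\begin{proof}
Let $a\in M_n$ and $t\in\Z^d$ with $|t|\leq n/2$. The pattern $x[a+t,(K'+31)n]$
determines $t$, since $a$ is the only marker within $n/2$ of $a+t$. It also determines
the star of $a$. By \eqref{eq:H}, the number of stars is bounded independently of $n$.
So are the number of colors and the size of $V(\A_n)$.

Number the colors and the vectors. Record the stars and the relations $e+e'=e''$ in
terms of these numbers. Record also the cell containing each $e/n$ in a fixed finite
partition of $B(0,30)$ into sets of diameter at most $\eta$. There are finitely many
possible records, and atlases with the same record are $\eta$-similar.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\A$ and $\A'$ be $\eta$-similar atlases of scales $n$ and $m$, with
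$\eta\leq1/100$, and let $\Lambda$ be legal for $\A$. There is a map
$\Phi:\Lambda\to\Z^d$, unique up to translation, such that
$\Phi(b)-\Phi(a)=\varphi(b-a)$ for adjacent points. Moreover:
\begin{enumerate}[\rm (i)]
\item $\left|\frac nm(\Phi(b)-\Phi(a))-(b-a)\right|\leq2\eta|b-a|$ for all
$a,b\in\Lambda$;
\item the set $\Phi(\Lambda)$, with the corresponding colors, is legal for $\A'$, and
the star of $\Phi(a)$ is the image of the star of $a$;
\item for $R\geq5n$, the patch $\Lambda[a,2R]$ determines
$\Phi(\Lambda)[\Phi(a),Rm/n]$, by a rule independent of $\Lambda$.
\end{enumerate}
\end{lemma}

We call $\Phi$ the \emph{transfer} of $\Lambda$ to the scale $m$.

\begin{proof}
The map exists by Lemma~\ref{lem:primitive}, and (i) is \eqref{eq:lipschitz} for the
function $\frac nm\varphi(b-a)-(b-a)$. In particular $\Phi$ is injective.

For (ii), we must show that $a$ and $b$ are adjacent if $|\Phi(b)-\Phi(a)|\leq30m$. By
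(i), $|b-a|\leq31n$, so $a$ and $b$ are both adjacent to a point $c$ near their
midpoint. The image of the star of $c$ is a star of $\A'$, hence
$\varphi(c-a)+\varphi(b-c)\in V(\A')$. Therefore $b-a\in V(\A)$ and $|b-a|\leq30n$.

For (iii), if $|\Phi(b)-\Phi(a)|\leq Rm/n$, then $|b-a|\leq1.1R$, and a chain from $a$
to $b$ stays in $B(a,2R)$.
\end{proof}

\section{Finding a linearly repetitive tiling}\label{sec:LR}

The configuration $x$ need not be repetitive. We look at places and scales where it has
almost as few patterns as possible. There, no pattern can be missing from a large ball.

\begin{proposition}\label{prop:LR}
If $x$ satisfies \eqref{eq:H}, then every SFT containing $x$ contains a linearly
repetitive configuration.
\end{proposition}

\begin{proof}
Put $c=(\eps/2)^d$. For large $r$ and every $b\in\Z^d$, there are at least $cr^d$
distinct patterns $x[b+t,r]$ with $|t|\leq\eps r/2$.

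Call a real number $\mu$ \emph{admissible} if for every $Q\geq1$ there are $a\in\Z^d$
and an integer $n\geq Q$ such that, for all $r\in[n,Qn]$, at most $\mu r^d$ distinct
patterns of radius $r$ are centered in $B(a,Qn)$. The number $C$ is admissible and $0$
is not. Choose an admissible $\mu$ such that $\mu-c$ is not admissible. Then there is
$L\geq1$ such that, for every $a\in\Z^d$ and every integer $n\geq L$, more than
$(\mu-c)r^d$ patterns of some radius $r\in[n,Ln]$ are centered in $B(a,Ln)$.

For large $Q$, let $a_Q$ and $n_Q$ be given by the admissibility of $\mu$ with the
parameter $(2L+1)Q$. We claim that, for all integers $\rho\in[n_Q,Qn_Q]$ and all
$b,b'\in\Z^d\cap B(a_Q,Qn_Q)$,
\begin{equation}\label{eq:local-LR}
\text{the pattern $x[b,\rho]$ occurs with center in $B(b',3L\rho)$.}
\end{equation}
Indeed, more than $(\mu-c)r^d$ patterns of some radius $r\in[2\rho,2L\rho]$ are centered
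in $B(b',2L\rho)$. At least $cr^d$ are centered in $B(b,\eps r/2)$. Both balls lie in
$B(a_Q,(2L+1)Qn_Q)$, where there are at most $\mu r^d$ patterns. So $x[b+t,r]=x[b'',r]$
for some $|t|\leq\eps r/2$ and $b''\in B(b',2L\rho)$. Then $x[b,\rho]=x[b''-t,\rho]$,
which proves the claim.

By Lemma~\ref{lem:pigeonhole}, we may restrict to a sequence of values of $Q$ along which
the atlases $\A_{n_Q}$ are pairwise $\frac1{100}$-similar. Fix one of these scales $m$,
larger than the forbidden patterns of the SFT. Let $\Phi_Q$ be the transfer of
$M_{n_Q}(x)$ to the scale $m$ that sends the marker nearest to $a_Q$ to $0$, and let
$\Lambda_Q$ be its image.

Fix $R\geq K'm$ and a bounded region. Let $Q$ be large and let $\Phi_Q(b)$ and
$\Phi_Q(b')$ lie in this region. By Lemma~\ref{lem:transfer}(iii), the patch
$\Lambda_Q[\Phi_Q(b),R]$ is determined by $x[b,\rho]$ with $\rho=\lceil3Rn_Q/m\rceil$,
and every occurrence of this pattern is centered at a marker. By \eqref{eq:local-LR} and
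Lemma~\ref{lem:transfer}(i), the patch occurs in $\Lambda_Q$ within $13LR$ of
$\Phi_Q(b')$. Any accumulation point $\Lambda$ of the sets $\Lambda_Q$ is therefore legal
for $\A_m$ and linearly repetitive. The configuration $\dec(\Lambda)$ is linearly
repetitive, and it belongs to the SFT by Lemma~\ref{lem:decode}.
\end{proof}

\section{Finding a substitution}\label{sec:substitution}

\begin{proposition}\label{prop:substitution}
Let $x$ be linearly repetitive without nonzero period. Every SFT containing $x$ contains a
repetitive substitutive configuration $z$. The self-affine set $\Gamma$ of $z$ and its
expansion $A$ can be chosen such that
\begin{enumerate}[\rm (i)]
\item $A\Gamma$ is locally derivable from $\Gamma$, and $A^{-1}$ contracts the maximum
norm;
\item for every $R$, the descendants of any point of $\Gamma$, in every late enough
generation, include all points of $\Gamma$ in some ball of radius $R$.
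\end{enumerate}
\end{proposition}

The proof occupies this section. By Lemma~\ref{lem:easy}, $x$ satisfies \eqref{eq:H}. Let
$\eta\leq1/100$ be a small absolute constant, to be specified below. Take an infinite set
of scales with pairwise $\eta$-similar atlases. Fix $n$ in this set, larger than the
forbidden patterns of the SFT. Let $m$ be another element, so large that $m\geq100K'n$ and
that every star of $\A_n$ occurs in $M_n(x)$ with center in every ball of radius $m/10$.
One more condition on $m$ appears in \eqref{eq:close}. Unless stated otherwise, legal means
legal for $\A_n$.

\subsection{A combinatorial substitution}
For a legal set $\Lambda$, we transfer to the scale $m$, decode, and take the markers of
scale $n$:
\[
\Lambda\ \longmapsto\ \Phi(\Lambda)\ \longmapsto\ y=\dec(\Phi(\Lambda))
\ \longmapsto\ \omega(\Lambda)=M_n(y).
\]
All patterns of $y$ of radius $Km$ occur in $x$. So $\omega(\Lambda)$ is legal, and
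$\dec(\omega(\Lambda))=y$.

Say that $b\in\omega(\Lambda)$ is a \emph{child} of $a\in\Lambda$ if $\Phi(a)$ is the point
of $\Phi(\Lambda)=M_m(y)$ nearest to $b$. The color of $a$ determines $y[\Phi(a),K'm]$,
which is a pattern of $x$. Hence it determines the patch $\omega(\Lambda)[\Phi(a),40m]$ and
which points of this patch are children of $a$. All points of $\omega(\Lambda)$ within
$m/2$ of $\Phi(a)$ are children of $a$. In particular, every star occurs among the children
within $m/10$ of $\Phi(a)$.

Fix a star $s$ and a vector $t$ with $|t|\leq m/10$ such that each point $a$ with star $s$
has a child $\Phi(a)+t$ with star $s$. For $R\geq30n$, the patch $\Lambda[a,R]$ determines
$y[\Phi(a),Rm/(2n)]$ by Lemma~\ref{lem:transfer}(iii). Therefore
\begin{equation}\label{eq:contraction}
\Lambda[a,R]\ \text{ determines }\ \omega(\Lambda)[\Phi(a)+t,2R].
\end{equation}
Consider the legal sets having the star $s$ at $0$, and normalize the transfer by
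$\Phi(0)=-t$. Then $\omega$ maps this nonempty class to itself. By \eqref{eq:contraction},
its iterates converge to a fixed point. From now on,
\[
\Lambda=\omega(\Lambda),\qquad z=\dec(\Lambda),\qquad\text{so that}\qquad
\Lambda=M_n(z),\qquad\Phi(\Lambda)=M_m(z).
\]
The configuration $z$ belongs to the SFT. The \emph{cell} of $a\in\Lambda$ is the set of
points of $\Z^d$ whose nearest point of $\Lambda$ is $a$. The restriction of $z$ to this
cell is $a+W_i$, where $W_i$ depends only on the color $i$ of $a$. This gives
Definition~\ref{def:substitutive}(a).

Let $Z_k$ be the set of $a\in\Lambda$ having the same patch of radius $2^k\cdot30n$ as $0$.
The set $Z_0$ is relatively dense, and $\Phi(Z_k)+t\subset Z_{k+1}$ by
\eqref{eq:contraction}. As $\Phi$ is Lipschitz with relatively dense image, every $Z_k$ is
relatively dense. So $\Lambda$ and $z$ are repetitive.

Finally, let $a\in\Lambda$ and $R\geq10n$. By Lemma~\ref{lem:transfer}(i), the children of
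the points of $\Lambda\cap B(a,R)$ include all points of $\Lambda$ within
$0.98Rm/n-4m\geq2R+4n$ of $\Phi(a)$. Since the children of a single point already fill a
ball of radius $m/2$,
\begin{equation}\label{eq:balls}
\text{the successive generations of descendants of a point fill balls whose radii tend to
infinity.}
\end{equation}

\subsection{Straightening the substitution}
The map $\Phi$ is only approximately linear. We now move the points of $\Lambda$ to make it
linear. In dimension one, this is done by choosing the lengths of the tiles from an
eigenvector. Here we need an invariant subspace of dimension $d$ in a space of shape
parameters, compare \cite{CS06}.

The \emph{type} of a pair $(a,b)$ of adjacent points consists of their two colors and of
$b-a$. Let $H$ be the space of real functions $f$ on the types occurring in $M_n(x)$ such
that $f(a,b)+f(b,c)=f(a,c)$ for all pairwise adjacent points of $M_n(x)$. It has finite
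dimension, and we give it the supremum norm. Three pairwise adjacent points lie in one star,
so each $f\in H$ has a primitive on every legal set. This primitive has local increments. By
Lemma~\ref{lem:transfer}(ii), the similarity identifies $H$ with the analogous space at the
scale $m$.

We define two operators on $H$. Let $f\in H$ have the primitive $F$ on $M_n(x)$, and let
$\iota(p)$ be the marker of scale $n$ nearest to $p$. For adjacent points $a,b$ of $M_m(x)$,
the number $F(\iota(b))-F(\iota(a))$ is computed along a chain inside $B(a,40m)$. So it
depends only on the type of $(a,b)$. It is additive, and it defines an element $\Theta f$ of
$H$. The same local computation in $z$ shows that
\begin{equation}\label{eq:theta}
\text{if $F$ is a primitive of $f$ on $\Lambda$, then $F\circ\iota\circ\Phi$ is a primitive
of $\Theta f$ on $\Lambda$,}
\end{equation}
where $\iota(p)$ now denotes the nearest point of $\Lambda$.

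Next, let $\ell_f$ be the slope of the primitive of $f$ on $M_n(x)$, given by
Lemma~\ref{lem:slope}, and put $\Pi f(a,b)=\ell_f(b-a)$. Then $\Pi$ is a projection of rank
$d$ onto the linear forms. By \eqref{eq:lipschitz}, we have $|\ell_f(v)|\leq2\|f\|\,|v|/n$,
so $\|\Pi\|\leq60$. On a type with vector $e$, the value of $\Theta f$ is
$\ell_f(\varphi(e))+o(m)\|f\|$ as $m\to\infty$, because $n$ and $H$ are fixed. Since
$|\frac nm\varphi(e)-e|\leq\eta n$, we may choose $m$ so large that
\begin{equation}\label{eq:close}
\left\|\tfrac nm\Theta-\Pi\right\|\leq3\eta.
\end{equation}

On the circle $|\zeta-1|=1/2$, the resolvent
$(\zeta-\Pi)^{-1}=\Pi/(\zeta-1)+(1-\Pi)/\zeta$ has norm at most $242$. So for small $\eta$,
\[
\Pi'=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}\left(\zeta-\tfrac nm\Theta\right)^{-1}d\zeta
\]
is a real projection that commutes with $\Theta$, satisfies $\|\Pi'-\Pi\|=O(\eta)$, and has
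rank $d$. Here and below, the constants in $O(\cdot)$ are absolute.

Let $f_1,\dots,f_d$ be the images under $\Pi'$ of the coordinate forms. They differ from
these forms by $O(\eta n)$ in $H$. Let $F:\Lambda\to\R^d$ be a primitive of
$f=(f_1,\dots,f_d)$. By \eqref{eq:lipschitz}, if $\eta$ is small enough, then
\begin{equation}\label{eq:F}
|F(b)-F(a)-(b-a)|\leq|b-a|/100\qquad\text{for all }a,b\in\Lambda.
\end{equation}
Put $\Gamma=F(\Lambda)$, with the colors of $\Lambda$.

We check that $F$ is a shape change. It is bi-Lipschitz and has local increments. For
$p\in\R^d$, let $F(a)$ be a point of $\Gamma$ closest to $p$, and take $b\in\Lambda$ within
$4n$ of $a+p-F(a)$. Then
\[
|p-F(a)|\leq|p-F(b)|\leq4n+(|p-F(a)|+4n)/100,
\]
so $\Gamma$ is $5n$-dense. If $|F(b)-F(a)|\leq20n$, then $b-a$ is the only point of
$(\Lambda-a)\cap B(0,30n)$ within $0.3n$ of $F(b)-F(a)$, and the positions of these points
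are determined by the color of $a$. Since $\Gamma$ is $5n$-dense, it follows that $F^{-1}$ has
local increments. Thus $F$ is a shape change, and $\Gamma$ is repetitive.

As $\Gamma$ lies in no hyperplane, the $f_i$ are linearly independent. They form a basis of
the range of $\Pi'$, so $\Theta f=Af$ for a real $d\times d$ matrix $A$. By \eqref{eq:close},
\[
\left(\tfrac nmA-I\right)f=\left(\tfrac nm\Theta-\Pi'\right)f=O(\eta n).
\]
By \eqref{eq:lipschitz} and \eqref{eq:F}, we get $|(\frac nmA-I)v|=O(\eta)|v|$ for all
$v\in\Gamma-\Gamma$, and hence for all $v\in\R^d$ by relative density. For small $\eta$, this
gives $|Av|\geq\frac m{2n}|v|$. In particular $A$ is expanding. This is the last condition on
$\eta$.

By \eqref{eq:theta}, the maps $F\circ\iota\circ\Phi$ and $AF$ differ by a constant. Since
$A-I$ is invertible, we may add a constant to $F$ so that
\begin{equation}\label{eq:conjugacy}
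F(\iota(\Phi(a)))=AF(a)\qquad\text{for all }a\in\Lambda.
\end{equation}
For $a$ of color $j$, the set
\[
D_{ij}=\{F(b)-F(\iota(\Phi(a))): b\text{ is a child of $a$ of color $i$}\}
\]
is computed from $\Lambda[\Phi(a),40m]$, so it depends only on $i$ and $j$. It is nonempty.
Every point of $\Lambda$ is a child of exactly one point, so \eqref{eq:conjugacy} gives
\eqref{eq:self-affine}. Thus $z$ is substitutive.

Property (ii) of Proposition~\ref{prop:substitution} follows from \eqref{eq:balls}. For (i),
equation \eqref{eq:conjugacy} says that $A\Gamma=F(\iota(M_m(z)))$, with the corresponding
colors. A bounded patch of $\Gamma$ around $F(b)$ determines $z$ on a large ball around $b$.
So it determines whether $b=\iota(a)$ for some $a\in M_m(z)$, and the color of $a$. This
completes the proof of Proposition~\ref{prop:substitution}.\qed

\begin{remark}
By property (ii), every patch of $\Gamma$ occurs among the descendants of a single point. Under
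this condition, $\Gamma$ is the set of positions of the tiles of a self-affine tiling of $\R^d$
with expansion $A$ \cite{LMS03}. We do not need this fact.
\end{remark}

\part{Excluding anisotropic expansions}\label{part:2}

The expansion found in Section~\ref{sec:substitution} is close to a homothety, but its powers
might distort shapes more and more. In this part we return to $d=2$ and prove the following
rigidity statement.

\begin{proposition}\label{prop:rigidity}
Let $x$ be a tiling by an aperiodic set of Wang tiles, let $A$ be an invertible linear map and
let $E_0$ be a window. Suppose that there is $L$ such that $x$ is $L$-repetitive for $A^kE_0$
for every $k\in\Z$. Then $A$ is a similarity for some Euclidean norm.
\end{proposition}

\section{Return vectors in distorted windows}\label{sec:windows}

Assume throughout this part that the hypothesis holds and the conclusion fails. Then $A$ either
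has real eigenvalues of different moduli or is not diagonalizable over $\mathbb C$. We use linear
coordinates $(p_1,p_2)$ in which $A$ is diagonal or is a multiple of
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. They need not be related to the axes
of $\Z^2$. The notations $\area$ and $\lfloor p\rfloor$ keep their original meaning. By
\eqref{eq:compare}, after increasing $L$, the tiling $x$ is $L$-repetitive for all \emph{good}
windows, defined as follows.
\begin{itemize}
\item In the \emph{diagonal case}, they are the rectangles $[-s,s]\times[-t,t]$ with $s,t>0$.
\item In the \emph{shear case}, they are the dilates of the parallelograms
\[
E_t=\{p: |p_1-tp_2|\leq1,\ |p_2|\leq1\},\qquad t\in\R.
\]
\end{itemize}
In the shear case, we will use that
\begin{equation}\label{eq:shear}
\text{a vector $v$ with $0<|v_2|\leq b$ lies in $bE_k$ for an integer $k$ with
$|k|\leq|v_1/v_2|+1$.}
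\end{equation}

If $E$ is good and $r$ is large, all patterns on $rE$ occur with center in $LrE$, so there are at
most $2L^2\area(rE)$ of them. By Proposition~\ref{prop:repulsive}, there is one $\eps\in(0,1/2)$
such that, for each good $E$ and all large $r$, return vectors for $rE$ satisfy $\|v\|_E>\eps r$.
How large $r$ must be depends on $E$. Each argument below involves only finitely many windows,
chosen independently of $r$.

We first show that a return vector cannot lie in a good window of small area, whatever its shape.

\begin{lemma}\label{lem:area}
Let $\kappa=\eps^2/(41L^2)$. If $E$ and $E'$ are good and $\area(E')\leq\kappa\area(E)$, then for
all large $r$ no return vector for $rE$ lies in $rE'$.
\end{lemma}

\begin{proof}
Let $v\in rE'$ be a return vector for $rE$. Then $x(p+v)=x(p)$ for all real points $p$ of a
translate $U$ of $\frac r2E$. Suppose that distinct points $b,b'\in U\cap\Z^2$ have the same pattern
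on $2rE'$. Lemma~\ref{lem:paste}, with $u=b'-b$ and $\gamma=[b,b+v]$, shows that $b'-b=tv$ for some
real $t$. From $\|b'-b\|_E\leq r$ and $\|v\|_E>\eps r$ we get $|t|<1/\eps$. From
$\|b'-b\|_{E'}>2\eps r$ and $\|v\|_{E'}\leq r$ we get $|t|>2\eps$. So each pattern on $2rE'$ occurs
at most $1+1/(2\eps^2)\leq\eps^{-2}$ times with center in $U$. Counting the integer points of $U$
gives, for large $r$,
\[
\tfrac15r^2\area(E)\leq\eps^{-2}\cdot8L^2r^2\area(E'),
\]
which contradicts the choice of $\kappa$.
\end{proof}

For $u\in\Z^2$, let $D_u=\{p\in\Z^2: x(p)\neq x(p+u)\}$. A subset of the plane is \emph{$u$-free} if
it is disjoint from $D_u$. Near a large $u$-free region, the set $D_u$ can take only a bounded number
of forms.

\begin{lemma}\label{lem:repeat}
There is an integer $N$ such that the following holds for each good $E$, all large $r$ and all $u$.
Let $q_1,\dots,q_N\in D_u$, and suppose that for each $i$ there is $c_i\in q_i+4rE$ such that
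$c_i+rE$ is $u$-free. Then there are $i<j$ and an integer vector $v\in q_j-q_i+9rE$ such that
$q_i+v\in D_u$, $q_j-v\in D_u$, and $v$ is zero or a return vector for $rE$.
\end{lemma}

\begin{proof}
Fix a pattern $w$ of $x$ on $\frac r{2L}E$. Each of its extensions to $6rE$ in $x$ occurs with center
in $6LrE$, and its occurrences are more than $\eps r/(2L)$ apart for $\|\cdot\|_E$. Comparing areas,
we see that $w$ has at most $N_0=(1+24L^2/\eps)^2$ such extensions. Let $N>N_0^2$.

The pattern $w$ occurs at some $o_i\in c_i+\frac r2E$. This occurrence lies in a $u$-free set, so $w$
also occurs at $o_i+u$. For some $i<j$, the extensions at $o_i$ and $o_j$ are equal and so are those
at $o_i+u$ and $o_j+u$. Put $v=o_j-o_i$. Since $\|q_i-o_i\|_E$ and $\|q_j-o_j\|_E$ are at most $4.5r$,
this vector has the required properties.
\end{proof}

\section{Extending free corridors}\label{sec:corridors}

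The next lemma says that $D_u$ cannot close off the end of a $u$-free corridor.

\begin{lemma}\label{lem:step}
There are $s,\delta,h_0>0$ such that the following holds for each $h\in(0,h_0]$, all large $r$, all
$u\in\Z^2$ and all $p\in\R^2$. If $p+[-r,0]\times[-hr,hr]$ is $u$-free, then so is
$p+[-r,sr]\times I$ for some interval $I\subset[-hr,hr]$ of length $\delta hr/10$.
\end{lemma}

\begin{proof}
Choose $\delta$, and then $s$ and $h_0$, such that
\[
(100N\delta)^2\leq\kappa,\qquad s+h_0\leq\delta/10,\qquad2000Ns\leq\kappa.
\]
Move the origin of the coordinates to $p$. Put $g=\delta hr$. For $1\leq i\leq N$, let $I_i$ be the
interval of center $ig$ and length $g/10$. These intervals lie in $[0,hr/2]$. Suppose that each
$[0,sr]\times I_i$ contains a point $q_i\in D_u$. Define a good window by
\[
E=\begin{cases}
[-\frac1{20},\frac1{20}]\times[-\frac{\delta h}{100},\frac{\delta h}{100}]
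&\text{in the diagonal case,}\\[1mm]
\beta E_t\ \text{ with }\beta=\frac h{100},\ t=\frac1{40\beta}&\text{in the shear case.}
\end{cases}
\]
In both cases, $E$ is contained in $[-\frac1{20},\frac1{20}]\times[-\frac h{100},\frac h{100}]$ and
contains a point $w$ of first coordinate $\frac1{40}$. With $c_i=q_i-4rw$, the set $c_i+rE$ lies in
the given $u$-free rectangle. Lemma~\ref{lem:repeat} gives $i<j$ and $v=q_j-q_i+e$ with $e\in9rE$.

The points $q_i+v=q_j+e$ and $q_j-v=q_i-e$ belong to $D_u$ and to $[-r,\infty)\times[-hr,hr]$. So
their first coordinates are positive. It follows that $|v_1|\leq sr$ and $|e_1|\leq2sr$.

Next, $|e_2|\leq g/10$. This is clear in the diagonal case. In the shear case,
$|e_1-te_2|\leq9\beta r$ gives
\[
|e_2|\leq40\beta(2s+9\beta)r\leq(s+h)hr\leq g/10.
\]
Hence $g/2\leq v_2\leq Ng$. In particular $v\neq0$, so $v$ is a return vector for $rE$.

In the diagonal case, $v\in rE'$ with $E'=[-s,s]\times[-N\delta h,N\delta h]$, and
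$\area(E')/\area(E)=2000Ns$. In the shear case, \eqref{eq:shear} gives $v\in rE'$ with
$E'=N\delta hE_k$, where the integer $k$ is bounded independently of $r$, and
$\area(E')/\area(E)=(100N\delta)^2$. Both cases contradict Lemma~\ref{lem:area}.
\end{proof}

\begin{lemma}\label{lem:corridor}
For all $\rho,T>0$ there is $\theta\in(0,\rho)$ such that the following holds for all large $r$, all
$u$ and all $p$. If $p+[0,\rho r]^2$ is $u$-free, then so is $p+[0,Tr]\times I$ for some interval
$I\subset[0,\rho r]$ of length $\theta r$. In the diagonal case, the same holds with the coordinates
exchanged.
\end{lemma}

\begin{proof}
Start with a rectangle of length $\rho r$ and height $2h_0\rho r$ in the square, and apply
Lemma~\ref{lem:step} $\lceil T/(s\rho)\rceil$ times with $\rho r$ in place of $r$. Each step moves the
right end by $s\rho r$ and multiplies $h$ by $\delta/20$. In the diagonal case, the family of good
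windows is invariant under the exchange of coordinates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigidity}]
The square $S=[-1,1]^2$ is good in both cases. Put $\rho=1/(10L)$ and let $r$ be large. Below we
choose $o\in\Z^2$ and $v\neq0$ such that $x$ has the same pattern on $o+rS$ and $o+v+rS$. Given $o$,
the pattern on $o+\rho rS$ occurs again at some $o+u$ with
\[
u\in[r/10,3r/10]\times[-3r/10,-r/10].
\]
Move the origin of the coordinates to $o$. The square $[0,\rho r]^2$ is $u$-free. For every point $a$
of this square, the segment $[a,a+u]$ lies in $\frac r2S$, so $x(p+v)=x(p)$ on it. To contradict
Lemma~\ref{lem:paste}, it remains to join such a point $a$ to $a+v$ by a path on which
$\det(u,\cdot)$ is strictly monotone, and which runs inside a $u$-free set at a distance proportional
to $r$ from its boundary.

\emph{Diagonal case.} Take any $o$. By $L$-repetitivity, we can choose $v\in[Lr,3Lr]^2$.
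Lemma~\ref{lem:corridor} gives a $u$-free corridor $[0,4Lr]\times I$, where $I\subset[0,\rho r]$ has
length $\theta r$. This corridor contains the square $[v_1,v_1+\theta r]\times I$. Applying the lemma
vertically to this square gives a $u$-free corridor $I'\times[\min I,\min I+4Lr]$, where
$I'\subset[v_1,v_1+\theta r]$ has length $\theta'r$. Let $b$ be the center of $I'\times I$ and let
$a=b-(v_1,0)$. Then $a\in[0,\rho r]^2$, and the path $[a,b]\cup[b,a+v]$ runs along the middle of the
two corridors. Since $u_1>0>u_2$, the function $\det(u,\cdot)$ is strictly monotone on it.

\emph{Shear case.} Put $b=\sqrt\kappa$ and $T=9L^2/b$. Let $\theta$ be given by
Lemma~\ref{lem:corridor} for $\rho$ and $T+1$. We may assume that $\theta<\eps$. A rectangle with sides
$Tr$ and $br$ has area $\frac94L^2\area(rS)$, so it contains more integer points than there are
patterns on $rS$. We can thus choose $o$ and $v\neq0$ with $0\leq v_1\leq Tr$ and $|v_2|\leq br$.

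If $|v_2|\geq\theta r/4$, then $v\in rbE_k$ for a bounded integer $k$ by \eqref{eq:shear}, which
contradicts Lemma~\ref{lem:area}. So $|v_2|<\theta r/4$. Since $\|v\|_S>\eps r$, we have $v_1>\eps r$.
Then $|v_2/v_1|<1/4$ while $|u_2/u_1|\geq1/3$, so $u$ and $v$ are not parallel. Take a $u$-free corridor
$[0,(T+1)r]\times I$ of height $\theta r$ with $I\subset[0,\rho r]$, and let $a$ be the point of its
middle line with $a_1=\rho r$. The segment $[a,a+v]$ is the required path.
\end{proof}

\part{Main results and consequences}\label{part:3}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:one-tiling}]
A tiling of quadratic complexity satisfies \eqref{eq:H} by Proposition~\ref{prop:repulsive}.
Proposition~\ref{prop:LR} gives a linearly repetitive tiling. It has no nonzero period, so
Proposition~\ref{prop:substitution} gives a substitutive tiling.
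\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension-d}]
Apply Proposition~\ref{prop:substitution} to any configuration of the SFT.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X$ is the only minimal subshift of an aperiodic Wang shift. Every repetitive tiling
then belongs to $X$, and all elements of $X$ have the same patterns. Lemma~\ref{lem:easy} gives
(iii)$\Rightarrow$(ii)$\Rightarrow$(i), and Theorem~\ref{thm:one-tiling} gives (i)$\Rightarrow$(ii).

Assume (ii). Let $z$, $F:\Lambda\to\Gamma$ and $A$ be given by Proposition~\ref{prop:substitution}. As
$z$ is repetitive, it belongs to $X$, so it is linearly repetitive. By Lemma~\ref{lem:invariance}, the
set $\Gamma$ is $L$-repetitive for $B=B(0,1)$ for some $L$. By Lemma~\ref{lem:slope}, we have
$F(b)-F(a)=G(b-a)+o(|b-a|)$ for a linear map $G$, which is invertible because $F$ is bi-Lipschitz.

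By \eqref{eq:self-affine} and Proposition~\ref{prop:substitution}(i), the sets $\Gamma$ and $A\Gamma$ are
locally derivable from each other. Hence $\Gamma$ is locally derivable from $A^k\Gamma$ for every
$k\in\Z$. The set $A^k\Gamma$ is $L$-repetitive for $A^kB$. Applying Lemma~\ref{lem:invariance} three
times, we find that $z$ is $8L$-repetitive for
\[
G^{-1}A^kB=(G^{-1}AG)^k\,G^{-1}B\qquad\text{for every }k\in\Z.
\]
By Proposition~\ref{prop:rigidity}, the map $G^{-1}AG$ is a similarity for some Euclidean norm. The same
is then true of $A$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
We may assume that the SFT is a Wang shift. By Proposition~\ref{prop:repulsive}, all its tilings are
repulsive with the same constant $\eps$. So each minimal subshift has at least $(\eps r/2)^2$ patterns of
each large radius $r$. Distinct minimal subshifts share no pattern of large radius, so their number is
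finite. Let $X$ be one of them. In each of the others, choose a pattern that does not occur in $X$, and
forbid it. This gives an aperiodic SFT whose only minimal subshift is $X$, and Theorem~\ref{thm:main}
applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:frequencies}]
Unique ergodicity follows from linear repetitivity \cite{LP03}. Keep the notation of the proof of
Theorem~\ref{thm:main}, and put $\lambda=|\det A|$. Classify the points of $\Gamma$ by their patches of
radius $R$. Since $A^{-1}$ is a contraction, for large $R$ the class of a point determines the classes of
its children. This gives a nonnegative integer matrix $M$, which is primitive by
Proposition~\ref{prop:substitution}(ii) and repetitivity.

The vector $\nu$ of the densities of the classes is positive, and \eqref{eq:self-affine} gives
$M\nu=\lambda\nu$. By the Perron--Frobenius theorem, $\lambda$ is a simple eigenvalue of $M$. So
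$\lambda$ is algebraic and $\nu$ is proportional to a vector with entries in $\Q(\lambda)$. The
corresponding subsets of $\Lambda$ have densities $|\det G|\,\nu$.

Given a pattern, take $R$ so large that the class of $F(a)$ determines the number of its occurrences
centered in the cell of $a$. The class also determines the size of this cell. The frequency of the pattern
is then a quotient of two integer linear forms in $\nu$, so it belongs to $\Q(\lambda)$.
\end{proof}

\section{The domino problem}\label{sec:domino}

Two similar atlases give a finite proof that a set of tiles tiles the plane. Say that a colored set
$\Lambda\subset\Z^2$ is \emph{legal up to $R$} for an atlas if $0\in\Lambda$ and the stars of all points of
$\Lambda\cap B(0,R)$ belong to the atlas.

\begin{definition}\label{def:certificate}
A \emph{certificate} for a set $\T$ of Wang tiles consists of
\begin{enumerate}[\rm (a)]
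\item an atlas $\A$ of scale $n$ whose colors are correctly tiled squares of a common radius at least $40n$,
which agree on their overlaps within each star;
\item an atlas $\A'$ of scale $m\geq100n$ that is $\frac1{100}$-similar to $\A$;
\item for each color $j$ of $\A'$, a nonempty set $\psi(j)\subset\Z^2\cap B(0,4m)$ colored by the colors of
$\A$, with the following property: for each star of $\A'$, the sets $a+\psi(j)$, where $a$ is a point of
color $j$ in the star, are disjoint, and in their union the points contributed by $a=0$ have their stars in
$\A$;
\item a finite set that is legal up to $1000n$ for $\A$.
\end{enumerate}
\end{definition}

A certificate is a finite object, and one can check it by a finite computation.

\begin{lemma}\label{lem:certificate}
A set of Wang tiles that has a certificate tiles the plane. An aperiodic set of Wang tiles that admits a
tiling of quadratic complexity has a certificate.
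\end{lemma}

\begin{proof}
Let $\Lambda$ be legal up to $R\geq1000n$ for $\A$. As in Section~\ref{sec:atlas}, every point of $B(0,R)$ is
within $4n$ of $\Lambda$. Run the proofs of Lemmas~\ref{lem:primitive} and~\ref{lem:transfer} with the part of
the grid $n\Z^2$ inside the square $B(0,R-10n)$. They define the transfer $\Phi$ on $\Lambda\cap B(0,R-100n)$,
with $\Phi(0)=0$, and show that its image is legal up to $R'=Rm/(2n)$ for $\A'$.

Replace each point $a$ of color $j$ of this image with $|a|\leq R'$ by $a+\psi(j)$. By (c), these sets are
disjoint, and the points of their union of norm at most $R'-14m$ have their stars in $\A$. After a translation
by at most $4m$, we obtain a set that is legal up to $R'-18m\geq2R$ for $\A$. By (d), induction and
compactness, there is a legal set for $\A$. By (a) and the first paragraph of the proof of
Lemma~\ref{lem:decode}, its colors form a tiling.

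Conversely, let $x$ be a tiling of quadratic complexity by an aperiodic set. It satisfies \eqref{eq:H} by
Proposition~\ref{prop:repulsive}. Lemma~\ref{lem:pigeonhole} gives $\frac1{100}$-similar atlases $\A_n$ and
$\A_m$ with $m\geq100K'n$. For $a\in M_m(x)$ of color $j$, let $a+\psi(j)$ be the set of points of $M_n(x)$
whose nearest point of $M_m(x)$ is $a$. As in Section~\ref{sec:substitution}, the colored set $\psi(j)$ depends
only on $j$. Conditions (a)--(d) hold because all stars involved occur in $x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:domino}]
Search in parallel for a square that cannot be tiled, for a doubly periodic tiling, and for a certificate.
Answer no if the first search succeeds, and yes if one of the others does. The answer is correct by
Lemma~\ref{lem:certificate}. If there is no tiling, the first search succeeds by compactness. If some tiling
has a nonzero period, then there is a doubly periodic tiling \cite{Rob71} and the second search succeeds.
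Otherwise the set is aperiodic, and the third search succeeds provided that some tiling has quadratic
complexity.
\end{proof}

\end{document}
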